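\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\def\bbR{\mathbb{R}}
\def\bbC{\mathbb{C}}
\def\bbM{\mathbb{M}}
\def\QFT{\mathfrak{A}}
\def\MM{\mathcal{M}}
\def\NN{\mathcal{N}}
\def\RR{\mathcal{R}}
\def\DD{\mathcal{D}}
\def\HH{\mathcal{H}}
\def\EE{\mathcal{E}}
\def\PP{\mathcal{P}}
\def\CC{\mathcal{C}}
\def\rce{\mathrm{rce}}
\def\supp{\mathrm{supp}}
\def\dmp{\widetilde{dp}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Null energy and the spin of particles\\ in locally covariant quantum field theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
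\maketitle

\begin{abstract}
We derive consequences of general local covariance which do not depend on any field equation. We consider a locally covariant quantum field theory, linear or not, whose Minkowski vacuum has the Bisognano--Wichmann property, and whose response to small metric perturbations is unitarily implemented and differentiable with polynomial energy bounds. We prove that the integral of its stress-energy tensor along a null plane generates the half-sided modular translations of that plane. This yields the averaged null energy condition and the modular Hamiltonians of wedges bounded by a curved null cut. We then prove that such a theory contains no free field of spin larger than one, massive or massless. The massive fields of spin $0$, $\frac12$ and $1$ satisfy our hypotheses, so the bound is sharp. For interacting theories with a linear energy bound we show that a particle of mass $m$ and spin $s>1$ has radius at least $s/(100\,m)$.
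\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction}

The principle of general local covariance \cite{BFV} asks that a quantum field theory be given on all globally hyperbolic spacetimes at once, as a functor. Its standard models are obtained by quantizing a field equation which is already available on every spacetime. This was done for linear Green-hyperbolic operators in \cite{BG}. Benini, Dappiaggi and Schenkel \cite{BDS} did it for affine ones, prompted by the shortage of exactly tractable models and by the difficulties of gauge theories. Such constructions do not tell us how large the class of locally covariant theories is. For this one has to ask the converse question: if a theory on Minkowski spacetime extends to curved spacetimes, by whatever method, what does this force upon it?

Two old problems belong here. The first is whether free fields of spin $s>1$ can be extended. The usual equations become inconsistent or acausal in external fields \cite{Buchdahl,VZ}, and a class of spin $\frac32$ operators is excluded in \cite{HM}. These results concern particular equations. For massless fields the theorem of Weinberg and Witten \cite{WW} rules out a covariant stress-energy tensor, but massive fields of any spin do have one \cite{MRS}. Physical arguments based on shock waves exclude massive elementary particles with $s>2$ \cite{CEMZ,AKT}, while they leave room for $s=2$ \cite{BHJR}.

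The second problem is the averaged null energy condition (ANEC). Rigorous proofs are known for free fields \cite{Klinkhammer,WY} and for massive theories in two dimensions \cite{Verch}. For interacting theories in higher dimensions there are arguments based on path integrals \cite{FLPW} and on operator product expansions \cite{HKT,KSD}. A stronger statement was predicted in \cite{Wall,FLPW,CTT}: the averaged null energy should be the difference between the modular Hamiltonian of a wedge and that of a wedge deformed along its horizon. This identity links the stress-energy tensor to the entropy inequalities of \cite{CF}. To our knowledge it has been proved only for free fields \cite{MTW}.

In this paper we solve both problems for locally covariant theories which are \emph{regular} in the sense of Definition \ref{def:regular}. In null coordinates $(u,v,y)$, we show in Theorem \ref{theo:main} that
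\begin{equation}\label{eqn:intro}
\int f(y)\,T_{uu}(u,0,y)\,du\,d^2y=\frac{1}{2\pi}\big(\log\Delta_f-\log\Delta\big)\geq 0
\end{equation}
in expectation values on a dense set of vectors. Here $f\geq0$, and $\Delta$, $\Delta_f$ are the vacuum modular operators of the wedges with edges $u=0$ and $u=-f(y)$ in the plane $v=0$. The existence of the integral as a limit is part of the result. From (\ref{eqn:intro}) we deduce that a regular theory contains no free field of spin $s>1$ (Theorem \ref{theo:spin}), and we obtain a lower bound on the size of interacting particles of such spin (Theorem \ref{theo:size}). The theory may be nonlinear, and its morphisms need not be injective, so gauge theories are included. We do not construct interacting models, and we make no claim about extensions which are not regular.

The analytic part of the proof adapts an idea of \cite{MSS,HKT}: continue a correlation function to complex boosts and bound it on both edges of its domain. We replace the operator insertions used there by a perturbation of the metric. The time-slice axiom then gives an exact inclusion of von Neumann algebras, which takes the place of the operator product expansion. The use of time delays to constrain spin goes back to \cite{CEMZ}. We also use the transverse densities \cite{Soper} and the angular conditions \cite{CJ} of light-front physics.

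The paper is organized as follows. Section \ref{sec:prelim} fixes the hypotheses and recalls the modular theory we need. In Section \ref{sec:rce} we compute the effect of two kinds of metric perturbations on local algebras. Section \ref{sec:anec} proves (\ref{eqn:intro}). Massive particles are studied in Section \ref{sec:size} and free fields in Section \ref{sec:free}. In Section \ref{sec:example} we verify the hypotheses for the Klein--Gordon, Dirac and Proca fields and return to the affine theories of \cite{BDS}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{\label{sec:prelim}Preliminaries and notation}

Spacetimes are four-dimensional, with signature $(-,+,+,+)$. Inner products are antilinear in the first argument. The letter $C$ denotes constants which may change from line to line.

\subsection{Locally covariant theories}

The category $\mathsf{Loc}$ has as objects the oriented and time-oriented globally hyperbolic spacetimes. Its morphisms are the isometric embeddings which preserve both orientations and have open, causally convex image.

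\begin{defi}\label{def:theory}
A {\bf locally covariant theory} is a functor $\QFT$ from $\mathsf{Loc}$ to the category of unital $C^\ast$-algebras and unital $\ast$-homomorphisms which satisfies the time-slice axiom: a morphism whose image contains a Cauchy surface is mapped to an isomorphism.
\end{defi}

To include fields of half-integer spin one equips the objects with spin structures. Nothing below changes, since we only use open subsets of $\bbR^4$ with metrics and embeddings close to the standard ones, and these inherit spin structures and lifts by continuity.

Let $\bbM=(\bbR^4,\eta)$ be Minkowski spacetime. Let $h$ be a small symmetric tensor with compact support $K$, and put $\bbM[h]=(\bbR^4,\eta+h)$. The sets $J^\pm(K)$ are the same for both metrics. The flat regions $M^\pm=\bbR^4\setminus J^\mp(K)$ contain Cauchy surfaces of $\bbM$ and of $\bbM[h]$. The {\bf relative Cauchy evolution} \cite{BFV,FV} is the composition of the resulting isomorphisms
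\begin{equation}\label{eqn:rce}
\rce[h]:\ \QFT(\bbM)\to\QFT(M^+)\to\QFT(\bbM[h])\to\QFT(M^-)\to\QFT(\bbM)~.
\end{equation}

\subsection{Regular theories}

A {\bf vacuum representation} is a representation $\pi$ of $\QFT(\bbM)$ on a Hilbert space $\HH$, together with a strongly continuous unitary representation $U$ of the covering of the Poincar\'e group. We require that $U$ implements the automorphisms given by the functor, satisfies the spectrum condition and fixes a unit vector $\Omega$. We write
\begin{equation*}
U(x)=e^{-iP\cdot x}~,\qquad H=P^0~,\qquad \|\psi\|_N=\|(1+H)^N\psi\|~,
\end{equation*}
and denote by $\DD$ the Fr\'echet space on which all these norms are finite. For $O\subseteq\bbM$ open and causally convex, $\RR(O)$ is the von Neumann algebra generated by the image of $\QFT(O)$ under $\pi$.

We use the coordinates $u=t-x^1$, $v=t+x^1$ and $y=(x^2,x^3)$, so that $\eta=-du\,dv+dy^2$. We write $U(a\partial_u)=e^{iaP_u}$; then $0\leq P_u\leq H$. Put
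\begin{equation*}
W_b=\{u<0,\ v>b\}~,\qquad \MM_b=\RR(W_b)~,\qquad \MM=\MM_0~.
\end{equation*}
For $w>0$ let $D(w)$ represent the boost $(u,v,y)\mapsto(u/w,wv,y)$. It satisfies
\begin{equation}\label{eqn:boostbound}
\|D(w)\psi\|_N\leq\max(w,1/w)^N\,\|\psi\|_N~.
\end{equation}

A Hermitian form $X$ on $\DD$ is {\bf energy bounded} if $|\ip{\psi'}{X\psi}|\leq C\|\psi'\|_N\|\psi\|_N$ for some $N$. Unitaries $S_\epsilon$, $0\leq\epsilon\leq\epsilon_0$, form a {\bf regular family} with generator $X$ if $X$ is energy bounded and, for some $N$,
\begin{equation}\label{eqn:family}
\big|\ip{\psi'}{(S_\epsilon-1-i\epsilon X)\psi}\big|\leq C\,\epsilon^2\,\|\psi'\|_N\,\|\psi\|_N~,\qquad \psi,\psi'\in\DD~.
\end{equation}
Since $\|(S_\epsilon-1)\psi\|^2=-2\,\mathrm{Re}\ip{\psi}{(S_\epsilon-1)\psi}$, this implies
\begin{equation}\label{eqn:lipschitz}
\|(S_\epsilon-1)\psi\|=\|(S_\epsilon^\ast-1)\psi\|\leq C\,\epsilon\,\|\psi\|_N~.
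\end{equation}
The identity $SY-1=(S-1)+(Y-1)+(S-1)(Y-1)$ then shows that a product of regular families is regular, and that the generators add.

\begin{defi}\label{def:regular}
A locally covariant theory with a vacuum representation is {\bf regular} if the following two conditions hold.
\begin{itemize}
\item[(i)] $\Omega$ is cyclic and separating for $\MM$, and the modular objects $\Delta$, $J$ act geometrically. This means that $\Delta^{i\lambda}=D(e^{-2\pi\lambda})$, and that $J\RR(O)J$ commutes with $\RR(O')$ whenever $O'$ is causally disjoint from the image of $O$ under $(u,v,y)\mapsto(-u,-v,y)$.
\item[(ii)] There is a Poincar\'e covariant symmetric tensor field $T^{\mu\nu}(x)$ of energy bounded forms, with vanishing vacuum expectation value, such that the following holds. For every real compactly supported $h$ there is a regular family $S_\epsilon$ with
\begin{equation*}
\pi\big(\rce[\epsilon h](A)\big)=S_\epsilon^\ast\,\pi(A)\,S_\epsilon~,
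\end{equation*}
whose generator is $\frac12T(h)=\frac12\int h_{\mu\nu}T^{\mu\nu}\,d^4x$.
\end{itemize}
\end{defi}

\begin{rem}
Condition (i) is the Bisognano--Wichmann property. It is a theorem for nets generated by Wightman fields, bosonic or fermionic \cite{BW}. Condition (ii) is a quantitative form of the assumption by which \cite{BFV} define the stress-energy tensor. It says that a weak curvature pulse has a scattering operator which depends differentiably on its amplitude. As $N$ is arbitrary, couplings to curvature with any finite number of derivatives are allowed.
\end{rem}

From now on $\QFT$ is a regular theory.

\subsection{Null cuts and modular translations}

We need the following results. Part (i) is due to Borchers \cite{Borchers}, and part (ii) to Wiesbrock, Araki and Zsid\'o \cite{Wiesbrock,AZ}. They hold for any von Neumann algebra $\MM$ with a cyclic and separating vector $\Omega$.

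\begin{theo}\label{theo:hsm}
\begin{itemize}
\item[(i)] Let $V(a)=e^{iaQ}$ with $Q\geq0$ and $Q\Omega=0$. Suppose that $V(-a)\MM V(a)\subseteq\MM$ for $a\geq0$. Then
\begin{equation}\label{eqn:borchers}
\Delta^{i\lambda}V(a)\Delta^{-i\lambda}=V(e^{2\pi\lambda}a)~,\qquad JV(a)J=V(-a)~.
\end{equation}
\item[(ii)] Let $\NN\subseteq\MM$ be a von Neumann subalgebra for which $\Omega$ is cyclic, and suppose that $\Delta^{i\lambda}\NN\Delta^{-i\lambda}\subseteq\NN$ for $\lambda\geq0$. Then there is a group as in (i) with $\NN=V(-1)\MM V(1)$. Its generator is the closure of $\frac1{2\pi}(\log\Delta_\NN-\log\Delta)$.
\end{itemize}
\end{theo}

If a unitary group $V$ fixes $\Omega$, obeys the first relation in (\ref{eqn:borchers}) and satisfies $\NN=V(-1)\MM V(1)$, then
\begin{equation}\label{eqn:cocycle}
\Delta_\NN^{i\lambda}\Delta^{-i\lambda}=V(e^{2\pi\lambda}-1)~.
\end{equation}
Hence such a group is unique.

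For a bounded smooth function $f$ on $\bbR^2$ we define the {\bf null cut} and the deformed wedge
\begin{equation*}
\gamma_f=\{v=0,\ u=-f(y)\}~,\qquad W[f]=\{v>0\}\setminus J^+(\gamma_f)~.
\end{equation*}
The region $W[f]$ decreases as $f$ increases, $W[0]=W_0$, and the boost with parameter $w$ maps $W[f]$ to $W[f/w]$.

Let $0\leq f\in C_0^\infty(\bbR^2)$. The algebra $\RR(W[f])$ contains a translate of $\MM$, so Theorem \ref{theo:hsm} (ii) applies to it. We denote its modular operator by $\Delta_f$ and the resulting group by $V_f(a)=e^{iaP_f}$. Thus
\begin{equation}\label{eqn:Pf}
P_f=\tfrac1{2\pi}\,\overline{\log\Delta_f-\log\Delta}\geq0~,\qquad D(w)^\ast P_fD(w)=wP_f~.
\end{equation}

\begin{lem}\label{lem:Pf}
\begin{itemize}
\item[(i)] $\RR(W[af])\subseteq V_f(-a)\MM V_f(a)$ for all $a\in\bbR$, with equality for $a\geq0$.
\item[(ii)] $P_f$ commutes strongly with $P_u$, and $P_f\leq(\max f)\,P_u$. In particular $V_f(\pm\epsilon)$ are regular families with generators $\pm P_f$.
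\end{itemize}
\end{lem}
\begin{proof}
(i) For $a>0$ apply a boost to the case $a=1$. The reflection of $W[af]$ is $\{v<0\}\setminus J^-(\gamma_{-af})$. It is causally disjoint from $W[-af]$, because every point of the plane $v=0$ lies in $J^+(\gamma_{-af})\cup J^-(\gamma_{-af})$. By Definition \ref{def:regular} (i) and (\ref{eqn:borchers}),
\begin{equation*}
\RR(W[-af])\subseteq\big(J\RR(W[af])J\big)'=V_f(a)\MM V_f(-a)~.
\end{equation*}

(ii) Theorem \ref{theo:hsm} (i) applies to the group $e^{iaP_u}$ and each of the algebras $\MM$ and $\RR(W[f])$. Hence $\Delta_f^{i\lambda}\Delta^{-i\lambda}$ commutes with $P_u$, and by (\ref{eqn:cocycle}) so does $V_f$. Put $c=\max f$ and $V(a)=e^{iacP_u}V_f(-a)$. This group fixes $\Omega$ and obeys the first relation in (\ref{eqn:borchers}). For $a\geq0$,
\begin{equation*}
V(-a)\MM V(a)=V_f(a)\,\RR(W[ac])\,V_f(-a)\subseteq V_f(a)\,\RR(W[af])\,V_f(-a)=\MM~.
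\end{equation*}
So $V(-1)\MM V(1)$ satisfies the hypothesis of Theorem \ref{theo:hsm} (ii), and by uniqueness $V$ has a positive generator. It follows that $\|P_f\psi\|\leq c\|\psi\|_1$. The last claim now follows from the spectral theorem.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{\label{sec:rce}Relative Cauchy evolution of local algebras}

We shall use the following consequence of (\ref{eqn:rce}). Let $O\subseteq N\cap M^+$ and $N^-\subseteq N\cap M^-$, where all three regions $O$, $N^-$, $N$ are open and causally convex in $\bbM[h]$. Suppose that $N^-$ contains a Cauchy surface of $N$. For every $A\in\QFT(O)$ there is then an element $A^-\in\QFT(N^-)$ with the same image in $\QFT(N)$, and $\rce[h]$ maps the image of $A$ in $\QFT(\bbM)$ to that of $A^-$.

The first lemma expresses that $T$ is local and is a density for the momentum.

\begin{lem}\label{lem:local}
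\begin{itemize}
\item[(i)] If $O$ is causally disjoint from $\supp(h)$, then $S_\epsilon$ commutes with $\RR(O)$.
\item[(ii)] Let $n$ be a constant null vector. Let $\zeta(t)$ be smooth, equal to $0$ for $t\leq0$ and to $1$ for $t\geq1$. Let $O\subseteq\{t>1\}$ be bounded, and put
\begin{equation*}
h=\zeta'(t)\,\kappa(\vec x)\,(dt\otimes n^\flat+n^\flat\otimes dt)~,
\end{equation*}
where $\kappa\in C_0^\infty(\bbR^3)$ equals $1$ on a sufficiently large ball. Then $S_\epsilon U(\epsilon n)$ commutes with $\RR(O)$ for small $\epsilon$.
\end{itemize}
\end{lem}
\begin{proof}
For (i) take $N=N^-=O$.

For (ii) let $\Xi(x)=x+\epsilon\zeta(t)n$. Since $n$ is null, $\Xi^\ast\eta=\eta+\epsilon h$ wherever $\kappa=1$. Let $N$ be the preimage under $\Xi$ of a large double cone with base in $t=-1$, so that $O\subseteq N$. For small $\epsilon$, causal curves of $\eta+\epsilon h$ and of $\Xi^\ast\eta$ have speed at most $2$. Hence $N$ is causally convex in $\bbM[\epsilon h]$ if the ball is large enough, and $\Xi:N\to\bbM$ is a morphism. It restricts to the inclusion on $N^-=N\cap\{t<0\}$ and to the translation by $\epsilon n$ on $O$. Therefore $\rce[\epsilon h]$ acts on the image of $\QFT(O)$ as this translation.
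\end{proof}

Fix non-negative functions $\chi,\rho\in C_0^\infty(\bbR)$ with $\chi=1$ near $0$, $\supp(\rho)\subset(-1,1)$ and $\int\rho=1$. For $0\leq f\in C_0^\infty(\bbR^2)$ put
\begin{equation}\label{eqn:hf}
h_f=\chi(u)\,\rho(v)\,f(y)\,dv^2~.
\end{equation}
To first order, the metric $\eta+\epsilon h_f$ delays a light ray travelling along $u=0$ by $\epsilon f(y)$. The next lemma turns this into an inclusion of algebras.

\begin{lem}\label{lem:delay}
There is $c>0$ such that, for all small $\epsilon$ of either sign, the unitary $S_\epsilon$ implementing $\rce[\epsilon h_f]$ satisfies
\begin{equation}\label{eqn:delay}
S_\epsilon^\ast\,\MM_1\,S_\epsilon\subseteq U(-\partial_v)\,\RR\big(W[\epsilon f-c\epsilon^2]\big)\,U(\partial_v)~.
\end{equation}
\end{lem}
\begin{proof}
Let $g=\eta+\epsilon h_f$. For any function $\ell$,
\begin{equation*}
g^{-1}(d\ell,d\ell)=-4\,\partial_u\ell\,\partial_v\ell-4\epsilon\chi\rho f\,(\partial_u\ell)^2+|\nabla_y\ell|^2~.
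\end{equation*}
In particular $dv$ is null, and $v$ does not decrease along future directed causal curves. On the slab $|v|\leq1$ consider
\begin{equation*}
\ell=u+\epsilon f(y)\int_v^1\rho+\tfrac12c\,\epsilon^2(v-1)~.
\end{equation*}
On $\{\ell=0\}$ we have $u=O(\epsilon)$ and hence $\chi=1$. There $g^{-1}(d\ell,d\ell)\leq\epsilon^2(-2c+|\nabla f|^2)$, which is negative for large $c$. Since $\partial_u\ell>0$, future directed causal curves in the slab cannot leave $\{\ell\geq0\}$.

The set $\gamma=\{v=-1,\ \ell=0\}$ is the translate of $\gamma_{\epsilon f-c\epsilon^2}$ by $-\partial_v$. A future directed causal curve from $\gamma$ can reach $v=1$ only with $u=\ell\geq0$, and afterwards it runs in flat space. So it never meets $W_1$. Hence
\begin{equation*}
W_1\subseteq N:=\{v>-1\}\setminus J_g^+(\gamma)~.
\end{equation*}
The set $N$ is open because $\gamma$ is closed and past compact. It is causally convex, being the intersection of a future set and a past set. Moreover $W_1\subseteq M^+$.

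Put $N^-=N\cap M^-$. Along the past end of an inextendible timelike curve in $N$, either $v\to-1$ or $t\to-\infty$. In both cases the curve leaves $J^+(\supp(h_f))$ and so meets $N^-$. Since $N^-$ is causally convex, its Cauchy surfaces are therefore Cauchy surfaces of $N$. Points of $M^-$ have the same causal past for $g$ and for $\eta$. Thus $N^-$ is contained in the translate of $W[\epsilon f-c\epsilon^2]$ by $-\partial_v$. The observation at the beginning of this section, with $O=W_1$, gives (\ref{eqn:delay}).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{\label{sec:anec}The averaged null energy}

We first specify the states in which the averaged null energy will be evaluated. We write $O(r^{-\infty})$ for a quantity which is $O(r^{-k})$ for every $k$.

\begin{defi}\label{def:DW}
A vector $\xi\in\DD$ is {\bf wedge-local} if there are $b>0$ and operators $A_R\in\MM_b$, $R\geq1$, with $\|A_R\|\leq CR$ and $\|A_R\Omega-\xi\|=O(R^{-\infty})$. We denote by $\DD_W$ the set of all vectors
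\begin{equation}\label{eqn:psi}
\psi=\int_\bbR\vartheta_\sigma(\lambda)\,D(e^\lambda)\xi\,d\lambda~,\qquad\vartheta_\sigma(\lambda)=(\pi\sigma)^{-1/2}e^{-\lambda^2/\sigma}~,
\end{equation}
with $\xi$ wedge-local and $\sigma>0$.
\end{defi}

\begin{lem}\label{lem:dense}
$\DD_W$ is dense in $\DD$.
\end{lem}
\begin{proof}
By (\ref{eqn:boostbound}), the vector (\ref{eqn:psi}) lies in $\DD$ and tends to $\xi$ there as $\sigma\to0$. For $\varphi\in C_0^\infty(\bbR^4)$, the operator $U(\varphi)=\int\varphi(x)U(x)\,d^4x$ is continuous from $\HH$ to $\DD$. It converges pointwise on $\DD$ to the identity as $\varphi$ runs through an approximate unit. If $A$ belongs to the algebra of a translate of $W_0$ lying sufficiently deep inside $W_0$, then $U(\varphi)A\Omega$ is wedge-local. The vectors $A\Omega$ are dense in $\HH$, which proves the claim.
\end{proof}

The following proposition is the analytic core of the paper.

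\begin{propo}\label{propo:positive}
Let $S_\epsilon$ be a regular family with generator $X$ such that $S_\epsilon^\ast\MM_1S_\epsilon\subseteq\MM_{-1}$ for all $\epsilon$. Then, for every $\psi\in\DD_W$, the limit
\begin{equation*}
\lim_{r\to\infty}\frac1r\,\ip{D(r)\psi}{XD(r)\psi}
\end{equation*}
exists and is non-negative.
\end{propo}
\begin{proof}
We may assume that $\epsilon_0=1$ and $\|\psi\|=1$. For $|w|\geq1$ and $|\arg w|\leq\pi$, with the two sides of the negative axis distinguished, put
\begin{equation}\label{eqn:psiw}
\psi_w=\int_\bbR\vartheta_\sigma(\lambda-\log w)\,D(e^\lambda)\xi\,d\lambda~.
\end{equation}
This is a holomorphic $\DD$-valued function, and $\|\psi_w\|_N\leq C_N|w|^N$ for all $N\geq0$. For $r\geq1$ we have $\psi_r=D(r)\psi$. By analytic continuation, $\ip{\psi_{\bar w}}{\psi_w}=1$ and $\psi_{e^{i\pi}w}=\Delta^{1/2}\psi_w$. Define
\begin{equation*}
Z_\epsilon(w)=\frac1\epsilon\big(1-\ip{\psi_{\bar w}}{S_\epsilon\psi_w}\big)~,\qquad G(w)=\ip{\psi_{\bar w}}{X\psi_w}~.
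\end{equation*}
Both functions are holomorphic. Each $Z_\epsilon$ is bounded, $G$ is polynomially bounded, and $G(\bar w)=\overline{G(w)}$. By (\ref{eqn:family}),
\begin{equation}\label{eqn:ZG}
|Z_\epsilon(w)+iG(w)|\leq C\,\epsilon\,|w|^{2N}~.
\end{equation}
We study $Z_\epsilon$ on $\Gamma=\{|w|\geq1,\ 0\leq\arg w\leq\pi\}$. All constants below are independent of $\epsilon$.

\smallskip
\emph{Step 1: the real axis.} We claim that for real $x\in\Gamma$
\begin{equation}\label{eqn:realaxis}
\mathrm{Re}\,Z_\epsilon(x)\geq-C|x|^{1/2}-C\,\epsilon^{-1}|x|^{-2N}~.
\end{equation}
For $x>0$ this follows from unitarity. Let $x=re^{i\pi}$ and $R=r^{1/4}$. For $\theta\in\{0,-\pi\}$ put
\begin{equation*}
B_\theta=\int_{be^\lambda\geq1}\vartheta_\sigma(\lambda-\log r-i\theta)\,D(e^\lambda)A_RD(e^\lambda)^\ast\,d\lambda~.
\end{equation*}
Then $B_\theta\in\MM_1$ and $\|B_\theta\|\leq Cr^{1/4}$. Extending the integral to $\bbR$ changes $B_\theta$ by $O(r^{-\infty})$ in norm, because $\vartheta_\sigma$ is Gaussian. The extended operator belongs to $\MM$ and maps $\Omega$ to the vector (\ref{eqn:psiw}) with $A_R\Omega$ in place of $\xi$. Using $JB^\ast\Omega=\Delta^{1/2}B\Omega$ for $B\in\MM$, we obtain
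\begin{equation}\label{eqn:Btheta}
B_\theta\Omega=\psi_{re^{i\theta}}+O(r^{-\infty})~,\qquad JB_\theta^\ast\Omega=\psi_{re^{i(\theta+\pi)}}+O(r^{-\infty})~.
\end{equation}
Write $B=B_{-\pi}$ and $A'=JB_0J$. By Definition \ref{def:regular} (i), $A'$ commutes with $\MM_{-1}$, and hence with $S_\epsilon^\ast B^\ast S_\epsilon$. Up to errors $O(r^{-\infty})$ we therefore have
\begin{align*}
\ip{\psi_{\bar x}}{S_\epsilon\psi_x}
&=\ip{B\Omega}{S_\epsilon A'^\ast\Omega}
=\ip{S_\epsilon^\ast\Omega}{(S_\epsilon^\ast B^\ast S_\epsilon)A'^\ast\Omega}\\
&=\ip{S_\epsilon^\ast\Omega}{A'^\ast S_\epsilon^\ast B^\ast S_\epsilon\Omega}
=\ip{A'\Omega}{S_\epsilon^\ast B^\ast\Omega}+O(\epsilon\,r^{1/2})~.
\end{align*}
In the last step we used (\ref{eqn:lipschitz}) to replace $S_\epsilon\Omega$ and $S_\epsilon^\ast\Omega$ by $\Omega$. By (\ref{eqn:Btheta}), both $A'\Omega$ and $B^\ast\Omega$ equal the unit vector $J\psi_r$ up to $O(r^{-\infty})$. Hence
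\begin{equation*}
|\ip{\psi_{\bar x}}{S_\epsilon\psi_x}|\leq1+C\epsilon\,r^{1/2}+O(r^{-\infty})~,
\end{equation*}
which proves (\ref{eqn:realaxis}).

\smallskip
\emph{Step 2: a bound uniform in $\epsilon$.} If $\epsilon|x|^{2N}\geq1$, then (\ref{eqn:realaxis}) gives $\mathrm{Re}\,Z_\epsilon(x)\geq-C|x|^{1/2}$. Otherwise put $\epsilon'=|x|^{-2N}$. By (\ref{eqn:ZG}) we have $|Z_\epsilon(x)-Z_{\epsilon'}(x)|\leq C$, so the same bound follows from (\ref{eqn:realaxis}) for $\epsilon'$. On $|w|=1$, (\ref{eqn:ZG}) gives $|Z_\epsilon|\leq C$.

On $\Gamma$ we have $\mathrm{Re}\,(-iw)^{1/2}\geq(|w|/2)^{1/2}$. So there is $C'$ such that the harmonic function
\begin{equation*}
\mathrm{Re}\big(Z_\epsilon(w)+C'(-iw)^{1/2}\big)
\end{equation*}
is non-negative on $\partial\Gamma$ for every $\epsilon$. It tends to $+\infty$ at infinity, since $Z_\epsilon$ is bounded. By the minimum principle it is non-negative on $\Gamma$. Letting $\epsilon\to0$ in (\ref{eqn:ZG}) we find
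\begin{equation*}
\mathrm{Im}\big(G(w)+iC'(-iw)^{1/2}\big)\geq0\qquad\text{on }\Gamma~.
\end{equation*}

\smallskip
\emph{Step 3: the limit.} By the Nevanlinna representation on the half-plane $\mathrm{Im}\,w>1$, the quotient $G(w)/w$ converges to some $E\in[0,\infty)$ along the positive imaginary axis. By reflection it has the same limit along the negative imaginary axis. It is polynomially bounded on $\{\mathrm{Re}\,w\geq0,\ |w|\geq1\}$. By the Phragm\'en--Lindel\"of theorem it is bounded there, and by Lindel\"of's theorem it converges to $E$ uniformly in the argument of $w$. In particular $G(r)/r\to E$.
\end{proof}

For $\psi\in\DD$ the function $\ip{\psi}{T_{uu}(x)\psi}$ is smooth. We define
\begin{equation}\label{eqn:Er}
\EE_r(f,\psi)=\int\chi(u/r)\,r\rho(rv)\,f(y)\,\ip{\psi}{T_{uu}(u,v,y)\psi}\,du\,dv\,d^2y~.
\end{equation}
As $r\to\infty$, the cutoff in $u$ is removed and the integral concentrates on the plane $v=0$. We can now state the main result of this section.

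\begin{theo}\label{theo:main}
Let $\QFT$ be a regular locally covariant theory and let $0\leq f\in C_0^\infty(\bbR^2)$. Then, for all $\psi\in\DD_W$,
\begin{equation}\label{eqn:main}
\lim_{r\to\infty}\EE_r(f,\psi)=\ip{\psi}{P_f\psi}\geq0~,
\end{equation}
where $P_f$ is the modular generator (\ref{eqn:Pf}).
\end{theo}
\begin{proof}
Let $S_\epsilon$ implement $\rce[\epsilon h_f]$, for $\epsilon$ of either sign, and put
\begin{equation*}
Y_\epsilon=U(-\partial_v)\,V_f(-\epsilon)\,e^{ic\epsilon^2P_u}\,U(\partial_v)~.
\end{equation*}
Lemmas \ref{lem:delay} and \ref{lem:Pf} (i) give $S_\epsilon^\ast\MM_1S_\epsilon\subseteq Y_\epsilon\MM_{-1}Y_\epsilon^\ast$. By Lemma \ref{lem:Pf} (ii), the two families $S_{\pm\epsilon}Y_{\pm\epsilon}$, $\epsilon\geq0$, are regular with generators $\pm X$, where
\begin{equation*}
X=\tfrac12T(h_f)-U(-\partial_v)P_fU(\partial_v)~.
\end{equation*}
Proposition \ref{propo:positive} applies to both families. Hence $r^{-1}\ip{D(r)\psi}{XD(r)\psi}\to0$.

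We have $T^{vv}=4T_{uu}$ and $d^4x=\frac12du\,dv\,d^2y$. Covariance of $T$ and (\ref{eqn:Pf}) then give
\begin{equation*}
\frac1r\ip{D(r)\psi}{XD(r)\psi}=\EE_r(f,\psi)-\ip{U(\partial_v/r)\psi}{P_f\,U(\partial_v/r)\psi}~.
\end{equation*}
The last term converges to $\ip{\psi}{P_f\psi}$ by Lemma \ref{lem:Pf} (ii).
\end{proof}

We say that $T$ obeys a {\bf linear energy bound} if $\pm T(h)\leq C_h(1+H)$ for every real compactly supported $h$.

\begin{cor}\label{cor:anec}
\begin{itemize}
\item[(i)] $P_{f_1+f_2}=P_{f_1}+P_{f_2}$ on $\DD$.
\item[(ii)] If $T$ obeys a linear energy bound, then (\ref{eqn:main}) holds for all $\psi\in\DD$.
\item[(iii)] Let (\ref{eqn:main}) hold for $\psi$. Suppose that, for $(v,y)$ near $(0,y_0)$, the function $\ip{\psi}{T_{uu}\psi}$ is dominated by an integrable function of $u$. Then
\begin{equation*}
\int_{-\infty}^\infty\ip{\psi}{T_{uu}(u,0,y_0)\psi}\,du\geq0~.
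\end{equation*}
\end{itemize}
\end{cor}
\begin{proof}
The expression (\ref{eqn:Er}) is additive in $f$, so (i) follows from Lemmas \ref{lem:dense} and \ref{lem:Pf} (ii). For (ii), note that $\EE_r(f,\psi)=\frac1{2r}\ip{D(r)\psi}{T(h_f)D(r)\psi}$. By (\ref{eqn:boostbound}) these forms are bounded by $C(1+H)$ uniformly in $r\geq1$, and Lemma \ref{lem:dense} applies. Part (iii) follows by dominated convergence, letting $f$ concentrate at $y_0$.
\end{proof}

\begin{rem}
By Poincar\'e covariance these statements hold for every null plane. Part (i) is the additivity of modular Hamiltonians which underlies the Markov property of the vacuum \cite{CTT}. The proofs so far work unchanged in any dimension $d\geq3$.
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{\label{sec:size}The size of massive particles}

Let $s\in\{0,\frac12,1,\dots\}$ and $E=\mathrm{Sym}^{2s}\bbC^2$, with the natural action of $SL(2,\bbC)$. A future directed causal vector $p$ defines a positive semi-definite Hermitian form on $\bbC^2$, and hence a form $\ip{~}{~}_p$ on $E$. This form is polynomial in $p$ and satisfies $\ip{Ae'}{Ae}_{Ap}=\ip{e'}{e}_p$. It is definite for timelike $p$ and has rank one for null $p$. Let $\Sigma_m$ be the positive mass shell, with the measure $\dmp=d^3p/((2\pi)^32p^0)$.

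A {\bf particle} of mass $m>0$ and spin $s$ is a subspace of $\HH$ on which $U$ is equivalent to the representation
\begin{equation*}
(U(x,A)\psi)(p)=e^{-ip\cdot x}A\psi(A^{-1}p)
\end{equation*}
on functions $\psi:\Sigma_m\to E$, with norm $\|\psi\|^2=\int\ip{\psi(p)}{\psi(p)}_p\,\dmp$.

\begin{defi}\label{def:ff}
A {\bf form factor} of a particle is a continuous $\mathrm{End}(E)$-valued function $K^{\mu\nu}(p',p)$ such that
\begin{equation}\label{eqn:ff}
\ip{\psi'}{T^{\mu\nu}(x)\psi}=\iint\ip{\psi'(p')}{K^{\mu\nu}(p',p)\psi(p)}_{p'}\,e^{i(p-p')\cdot x}\,\dmp'\,\dmp
\end{equation}
for $\psi,\psi'\in C_0^\infty(\Sigma_m,E)$, with the usual normalization $K^{\mu\nu}(p,p)=2p^\mu p^\nu$.
\end{defi}

Write $K_n=K^{\mu\nu}n_\mu n_\nu$. Covariance of $T$ gives
\begin{equation}\label{eqn:Kcov}
A\,K_n(p',p)\,A^{-1}=K_{An}(Ap',Ap)~.
\end{equation}
Take $n=\partial_u$, and use the coordinates $k=-p\cdot n>0$ and $q=(p^2,p^3)$ on $\Sigma_m$. Then $\dmp$ is a multiple of $dk\,d^2q/k$. Let $p_0$ be the momentum at rest, for which $k=k_0=m/2$. The unipotent elements of $SL(2,\bbC)$ which fix $n$ act simply transitively on $\{k=k_0\}$. We denote by $\nu_q$ the one which maps $p_0$ to the point $(k_0,q)$. It is polynomial in $q$, and $\nu_q\nu_{q'}=\nu_{q+q'}$. On the Hilbert space $(E,\ip{~}{~}_{p_0})$ we define
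\begin{equation}\label{eqn:F}
F(q)=\frac1{2k_0^2}\,\nu_q^{-1}K_n(\nu_qp_0,p_0)~,\qquad F(0)=1~.
\end{equation}

\begin{propo}\label{propo:size}
Consider a particle with a form factor. Suppose that $\lim_r\EE_r(f,\psi)\geq0$ for all $f\geq0$ and $\psi\in C_0^\infty(\Sigma_m,E)$. Then
\begin{equation*}
F(q)=\int e^{iq\cdot y}\,d\mu(y)
\end{equation*}
for a positive $\mathrm{End}(E)$-valued measure $\mu$ on $\bbR^2$ of total mass $1$. If $s>1$, the {\bf radius} $r_0=\|\int|y|^2d\mu(y)\|^{1/2}$ satisfies
\begin{equation*}
r_0\geq\frac{s}{100\,m}~.
\end{equation*}
\end{propo}
\begin{proof}
Insert (\ref{eqn:ff}) into (\ref{eqn:Er}). The integral over $u$ gives an approximate delta function in $k-k'$, and the integral over $v$ tends to $1$. So the limit exists and is a positive multiple of
\begin{equation*}
\int\frac{dk}{k^2}\iint\Big(\int f(y)e^{i(q-q')\cdot y}d^2y\Big)\ip{\psi(k,q')}{K_n\big((k,q'),(k,q)\big)\psi(k,q)}_{(k,q')}\,d^2q'\,d^2q~.
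\end{equation*}
Choose $\psi(k,q)=\psi_1(k)\,\nu_q\psi_2(q)$. Let $|\psi_1|^2$ concentrate at $k_0$ and $f$ at $0$. By (\ref{eqn:Kcov}) we obtain
\begin{equation*}
\iint\ip{\psi_2(q')}{F(q'-q)\psi_2(q)}_{p_0}\,d^2q'\,d^2q\geq0~.
\end{equation*}
Bochner's theorem gives $\mu$. The Cauchy--Schwarz inequality for $\mu$ gives
\begin{equation}\label{eqn:Fbound}
\|F(q)-1\|\leq|q|\,r_0~.
\end{equation}

Fix $q\neq0$ and put $p'=\nu_qp_0$. Since $n\cdot(p'-p_0)=0$, we have $(p'-p_0)^2=|q|^2$. Choose the third spin axis along the spatial part of $p'$. The pure boost from $p_0$ to $p'$ is then $B=\mathrm{diag}(e^{\beta},e^{-\beta})$ with $\sinh\beta=|q|/2m$, and $Q=B^{-1}\nu_q$ lies in $SU(2)$. From $\mathrm{tr}(BQ)=\mathrm{tr}\,\nu_q=2$ we find that both diagonal entries of $Q$ equal $1/\cosh\beta$. Thus $Q$ is a rotation about an axis orthogonal to the third one, by an angle $2\theta$ with
\begin{equation*}
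\tan\theta=|q|/2m~.
\end{equation*}
For a suitable choice of the other axes, $Q$ acts on $E$ as $\exp(\theta(L_+-L_-))$, where $L_\pm$ are the spin raising and lowering operators.

Let $R_\alpha$ be the rotation by $\alpha$ about the third axis. It fixes $p_0$ and $p'$ and commutes with $B$. By (\ref{eqn:Kcov}) and (\ref{eqn:F}),
\begin{equation*}
R_\alpha\,QF(q)\,R_\alpha^{-1}=\frac1{2k_0^2}\,B^{-1}K_{R_\alpha n}(p',p_0)~.
\end{equation*}
The right hand side is quadratic in $R_\alpha n$, so it is a trigonometric polynomial in $\alpha$ of degree at most $2$. In the eigenbasis of the third spin component, the entries $(QF(q))_{j+3,j}$ therefore vanish. With (\ref{eqn:Fbound}) this gives
\begin{equation}\label{eqn:angular}
|Q_{j+3,j}|\leq|q|\,r_0=2m\,r_0\tan\theta~.
\end{equation}

Now let $s>1$. Take $j=-\frac32$ if $s$ is a half-integer and $j=-2$ otherwise. Each of the three factors $(s(s+1)-l(l+1))^{1/2}$, $l=j,j+1,j+2$, in $(L_+^3)_{j+3,j}$ is at least $s$. Only odd powers of $L_+-L_-$ of order at least $3$ contribute to $Q_{j+3,j}$, and $\|L_+-L_-\|=2s$. Choosing $q$ such that $\theta=1/(2s)$, we get
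\begin{equation*}
|Q_{j+3,j}|\geq\frac1{48}-\Big(\sinh1-1-\frac16\Big)>0.012~.
\end{equation*}
Since $\theta\leq\frac13$, we have $2\tan\theta\leq1.04/s$. The claim follows from (\ref{eqn:angular}).
\end{proof}

The measure $\mu$ describes how the null momentum of the particle is distributed in the transverse plane. Combining Proposition \ref{propo:size} with Corollary \ref{cor:anec} (ii), we obtain a quantum counterpart of M\o ller's bound on the size of a spinning body \cite{Moller}.

\begin{theo}\label{theo:size}
Let $\QFT$ be a regular locally covariant theory whose stress-energy tensor obeys a linear energy bound. Then every particle of mass $m>0$ and spin $s>1$ which has a form factor has radius at least $s/(100\,m)$.
\end{theo}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{\label{sec:free}Free fields}

For free fields we need to assume neither a linear energy bound nor the existence of a form factor. We write $[~,~]_\mp$ for the commutator if $s$ is an integer and for the anticommutator otherwise.

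\begin{defi}\label{def:free}
The theory {\bf contains a free field} of mass $m\geq0$ and spin $s$ if there is an operator-valued tempered distribution $\Phi(\varphi)$, $\varphi\in\mathcal S(\bbR^4,E)$, defined together with its adjoint on an invariant dense domain containing $\Omega$, with the following properties.
\begin{itemize}
\item[(i)] $\Phi$ is covariant under $U$ and solves the Klein--Gordon equation of mass $m$.
\item[(ii)] $[\Phi(\varphi')^\ast,\Phi(\varphi)]_\mp$ is a multiple of the identity, and $\|\Phi(\varphi)\Omega\|^2=\int_{\Sigma_m}\ip{\widehat\varphi(p)}{\widehat\varphi(p)}_p\,\dmp$.
\item[(iii)] The closure of $\Phi(\varphi)$ is affiliated with $\RR(O)$ if $\supp(\varphi)\subset O$.
\end{itemize}
\end{defi}

For $m>0$ such a field is obtained by differentiation from any of the usual descriptions of spin $s$, such as those of Fierz--Pauli and Rarita--Schwinger. For $m=0$ it is the field strength of helicity $s$. The definition concerns Minkowski spacetime only, and the theory may contain any number of other fields. By translation covariance, polynomials in $\Phi$ and $\Phi^\ast$ map $\Omega$ into $\DD$, continuously in the test functions.

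The next lemma says that free particles are pointlike. Its first part follows the classical argument for the Borchers class of a free field \cite{Epstein}.

\begin{lem}\label{lem:poly}
There are sesquilinear forms $\PP^{\mu\nu}(p',p)$ on $E$, polynomial in $p'$ and $p$, such that
\begin{equation}\label{eqn:poly}
\ip{\Phi(\varphi')\Omega}{T^{\mu\nu}(x)\Phi(\varphi)\Omega}=\iint\PP^{\mu\nu}(p',p)\big(\widehat\varphi'(p'),\widehat\varphi(p)\big)\,e^{i(p-p')\cdot x}\,\dmp'\,\dmp
\end{equation}
whenever $\widehat\varphi$ and $\widehat\varphi'$ are supported in $\{p^0>0\}$. Moreover $\PP^{\mu\nu}(p,p)=2p^\mu p^\nu\ip{~}{~}_p$ on $\Sigma_m$.
\end{lem}
\begin{proof}
Consider
\begin{equation*}
\CC^{\mu\nu}(x;\varphi',\varphi)=\big\langle\Omega,\big[\Phi(\varphi')^\ast,[T^{\mu\nu}(x),\Phi(\varphi)]\big]_\mp\Omega\big\rangle~,
\end{equation*}
a sum of four matrix elements of $T$ between vectors in $\DD$. If a regular family commutes with $\RR(O)$, then its generator commutes in the sense of forms with the fields affiliated with $\RR(O)$. So Lemma \ref{lem:local} (i) shows that $\CC$ vanishes if $\supp(\varphi)$ is spacelike to $x$. By the Jacobi identity and Definition \ref{def:free} (ii), it also vanishes if $\supp(\varphi')$ is spacelike to $x$.

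Thus $\CC^{\mu\nu}(0;\cdot,\cdot)$ is a distributional solution of the Klein--Gordon equation in both variables, whose Cauchy data at $t=t'=0$ are supported at the origin. These data are finite sums of derivatives of the delta function. Hence $\CC^{\mu\nu}(x;\varphi',\varphi)$ is a bidifferential expression at $x$, with constant coefficients, in the solutions which the causal propagator assigns to $\overline{\varphi'}$ and $\varphi$.

If $\widehat\varphi$ and $\widehat\varphi'$ are supported in $\{p^0>0\}$, then $\Phi(\varphi)^\ast$ and $\Phi(\varphi')^\ast$ annihilate $\Omega$, and $\Phi(\varphi)^\ast\Phi(\varphi')\Omega$ is a multiple of $\Omega$. In this case $\CC$ reduces to the left hand side of (\ref{eqn:poly}), which proves the first claim.

By Lemma \ref{lem:local} (ii), for every null vector $n$,
\begin{equation}\label{eqn:charge}
\int\zeta'(t)\,n_\nu\,\CC^{0\nu}(x;\varphi',\varphi)\,d^4x=\big\langle\Omega,\big[\Phi(\varphi')^\ast,[P\cdot n,\Phi(\varphi)]\big]_\mp\Omega\big\rangle
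\end{equation}
if $\varphi$ has compact support in $\{t>1\}$. We have removed the cutoff $\kappa$, which is possible because $\CC$ has spatially compact support in $x$ for such $\varphi$. Both sides are tempered distributions which solve the Klein--Gordon equation in $\varphi$, so (\ref{eqn:charge}) holds for all test functions. Inserting (\ref{eqn:poly}) gives $\PP^{0\nu}(p,p)n_\nu=2p^0(p\cdot n)\ip{~}{~}_p$. Null vectors span $\bbR^4$, and by Lorentz covariance the time direction is arbitrary. This proves the second claim.
\end{proof}

\begin{theo}\label{theo:spin}
If a regular locally covariant theory contains a free field of mass $m\geq0$ and spin $s$, then $s\leq1$.
\end{theo}
\begin{proof}
\emph{The massive case.} The vectors $\Phi(\varphi)\Omega$ span a particle, with wave functions $\widehat\varphi|_{\Sigma_m}$ in the Schwartz space $\mathcal S(\Sigma_m,E)$. Multiplying $\widehat\varphi$ by a cutoff in $p^0$ shows that (\ref{eqn:poly}) holds for all test functions. The Gram matrix of $\ip{~}{~}_p$ has constant determinant on $\Sigma_m$, so its inverse is polynomial there. By Lemma \ref{lem:poly} the particle therefore has a polynomial form factor.

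We check the hypothesis of Proposition \ref{propo:size}. Let $\varphi$ have compact support in $W_0$, and let $A$ be the closure of $\Phi(\varphi)$. It is affiliated with some $\MM_b$, $b>0$, and $\Omega$ lies in the domain of all powers of $A^\ast A$. The operators $A_R=A\,1_{[0,R]}(|A|)$ show that $\xi=\Phi(\varphi)\Omega$ is wedge-local. The corresponding vectors (\ref{eqn:psi}) lie in $\mathcal S(\Sigma_m,E)$ and converge to $\xi$ there as $\sigma\to0$. The vectors $\xi$ are dense in $\mathcal S(\Sigma_m,E)$. Indeed, a tempered distribution on $\Sigma_m$ annihilating them has a Fourier transform which vanishes on $W_0$ and is the boundary value of a function holomorphic in a tube, so it is zero. By Theorem \ref{theo:main}, $\lim_r\EE_r(f,\psi)\geq0$ on a dense subset of $\mathcal S(\Sigma_m,E)$.

On the other hand, for $\psi\in\mathcal S(\Sigma_m,E)$ the function $\ip{\psi}{T_{uu}\psi}$ is a finite sum of products of two wave packets with Schwartz profiles. In the coordinates $(k,q)$ such a profile is a Schwartz function on $\bbR^3$ which vanishes for $k\leq0$. This class is preserved by multiplication with $1/k$ and with $\exp(-iv(|q|^2+m^2)/4k)$. The wave packets are thus Schwartz functions of $(u,y)$, depending continuously on $v$ and $\psi$. Hence $\lim_r\EE_r(f,\psi)$ exists and is continuous on $\mathcal S(\Sigma_m,E)$, and so it is non-negative on this whole space.

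Proposition \ref{propo:size} now shows that $F$ is bounded. By (\ref{eqn:F}) it is a polynomial, so $F=1$. Thus $\mu$ is concentrated at the origin and $r_0=0$, which forces $s\leq1$.

\emph{The massless case.} Here Lemma \ref{lem:poly} allows us to apply the argument of \cite{WW}. Let $E_p$ be the quotient of $E$ by the null space of $\ip{~}{~}_p$; it is a line. If $\widehat\varphi(p)$ lies in this null space for all $p\in\Sigma_0$, then $\Phi(\varphi)\Omega=0$. So $\PP^{\mu\nu}(p',p)$ descends to $E_{p'}\times E_p$.

If $p$ and $p'$ are not collinear, choose a frame in which their spatial parts are opposite. The rotation by $\alpha$ about their common axis acts on $E_p$ and $E_{p'}$ by the opposite phases $e^{\pm is\alpha}$ and $e^{\mp is\alpha}$. By covariance, $\PP^{\mu\nu}(p',p)$ is then a tensor of rank two and of weight $\pm2s$ under these rotations. For $s>1$ it must vanish. By continuity $\PP^{\mu\nu}(p,p)=0$, which contradicts Lemma \ref{lem:poly}.
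\end{proof}

\begin{rem}
There is no conflict with the consistent propagation of massive spin $2$ fields on Einstein spacetimes, or with \cite{BHJR}. The metrics $\eta+\epsilon h_f$ are not Einstein, and local covariance requires the theory to exist on them too.
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{\label{sec:example}Example: Linear and affine theories}

The Klein--Gordon, Dirac and Proca fields define locally covariant theories through their Weyl or CAR algebras \cite{BFV,BG,Sanders}. For the scalar field, unitary implementability of the relative Cauchy evolution goes back to \cite{Wald}. We now verify the quantitative statement we need.

\begin{propo}\label{propo:example}
For $m>0$, the Klein--Gordon, Dirac and Proca theories are regular in their Fock vacuum representations.
\end{propo}
\begin{proof}
Condition (i) of Definition \ref{def:regular} holds by \cite{BW}. Let $\mathfrak h$ be the one-particle space, with complex structure $\mathsf j$ and energy $\omega\geq m$. The domains $\mathfrak h_k$ of $\omega^k$ are comparable with the Sobolev spaces of Cauchy data, up to a fixed shift of the index. The automorphism $\rce[\epsilon h]$ is induced by a real-linear map $\tau_\epsilon$ of Cauchy data, which preserves the symplectic form or, for the Dirac field, the scalar product.

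Each of the three fields satisfies a normally hyperbolic system. By the energy estimates, $\tau_\epsilon^{\pm1}$ are smooth in $\epsilon$, and each derivative is bounded on the scale $\mathfrak h_k$ with a finite loss. By finite propagation speed, $\tau_\epsilon-1$ only involves Cauchy data in a fixed compact set.

By propagation of singularities \cite{DH}, a solution of positive frequency in the past has a smooth negative frequency part in the future. The corresponding Sobolev estimates are locally uniform in the coefficients. The kernel of $\mathsf j$ decays exponentially away from the diagonal. Hence $[\mathsf j,\tau_\epsilon]=[\mathsf j,\tau_\epsilon-1]$ has a Schwartz kernel, bounded uniformly in $\epsilon$. Interpolating with the bounds on the $\epsilon$-derivatives shows that it is smooth in $\epsilon$ with values in the Schwartz kernels.

For small $\epsilon$ put
\begin{equation*}
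b_\epsilon=\tfrac12\log\big(-\mathsf j\,\tau_\epsilon^{-1}\,\mathsf j\,\tau_\epsilon\big)=\tfrac12\log\big(1-\mathsf j\,\tau_\epsilon^{-1}[\mathsf j,\tau_\epsilon]\big)~,\qquad z_\epsilon=\tau_\epsilon e^{-b_\epsilon}~.
\end{equation*}
Then $b_\epsilon$ is antilinear, with a Schwartz kernel depending smoothly on $\epsilon$, and $b_0=0$. The operator $z_\epsilon$ commutes with $\mathsf j$ and is therefore unitary. It satisfies $z_\epsilon=1+\epsilon\dot z+O(\epsilon^2)$ as a map $\mathfrak h_c\to\mathfrak h$, for some $c$.

The map $\tau_\epsilon$ is implemented by $\Gamma(z_\epsilon)\,e^{iq(b_\epsilon)}$. Here $\Gamma$ denotes second quantization, and $q(b)$ is the self-adjoint operator creating and annihilating pairs with kernel $b$. The number operator is bounded by $H/m$, so $\|q(b)\psi\|\leq C\|b\|_{\mathrm{HS}}\|\psi\|_1$. By the spectral theorem, $e^{iq(b_\epsilon)}$ is a regular family. On the $l$-particle space, with $z_i$ acting on the $i$-th factor,
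\begin{equation*}
\Gamma(z)-1=\sum_{i=1}^l(z_i-1)+\sum_{i=1}^l(z_1\cdots z_{i-1}-1)(z_i-1)~.
\end{equation*}
For $z=z_\epsilon$, the matrix elements of the second sum are bounded by $C\epsilon^2l^2\|\psi'\|_c\|\psi\|_c$. The first sum equals $\epsilon\,d\Gamma(\dot z)$ up to an error obeying the same bound. Since $l\leq H/m$, the family $\Gamma(z_\epsilon)$ is regular too.

Thus $\rce[\epsilon h]$ is implemented by a regular family. Its generator is the normal ordered quadratic operator associated with $\dot\tau_0$. This is the smeared Wick ordered stress-energy tensor \cite{BFV,Sanders,Benini}, which is covariant and energy bounded.
\end{proof}

These theories contain free fields of spin $0$, $\frac12$ and $1$: the scalar field, a chiral part of the Dirac field, and the self-dual part of the Proca field strength. Together with Theorem \ref{theo:spin}, this answers the extension problem for massive free fields.

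\begin{cor}
A free field of mass $m>0$ and spin $s$ is contained in a regular locally covariant theory if and only if $s\leq1$.
\end{cor}

\begin{rem}
Suppose that an affine Green-hyperbolic operator in the sense of \cite{BDS} is assigned functorially to every spacetime. The linearization functor of \cite[Section 7]{BDS}, followed by Weyl or CAR quantization, gives a theory as in Definition \ref{def:theory}; in the fermionic case one needs the positivity condition noted in \cite[Appendix A]{BDS}. Whenever this theory is regular, its free fields have spin at most one. So no regular choice of curvature couplings or sources in the affine framework produces a free field of higher spin. Theorem \ref{theo:spin} shows that nonlinear couplings to curvature cannot do so either.
\end{rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
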